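\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,scale=.75]{geometry}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main-theorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title[On the limiting behaviour of steady water waves]{On the limiting behaviour of steady water waves with arbitrary vorticity}
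\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the possible limits of periodic gravity waves on water of finite depth with an arbitrary bounded vorticity function, allowing critical layers and overhanging profiles. Symmetric waves that are monotone from crest to trough obey a priori bounds that depend on the vorticity only through its supremum. They can lose regularity in one way only, by forming a stagnant crest with an interior angle of exactly $120^\circ$. We deduce that, for every bounded $C^2$ vorticity function, every period and every conformal depth, a continuum of waves leads from a laminar flow either to such a highest wave or to a wave whose surface touches itself. No sign, smallness or spectral condition is imposed. A limiting wave of one of these two kinds exists even if the vorticity function is merely bounded and measurable.
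\end{abstract}
\maketitle

\section{Introduction}
The \emph{steady water-wave problem} with vorticity,
\begin{equation}\label{eq:euler}
\begin{aligned}
\Delta\psi&=\gamma(\psi) &&\text{in }\Omega,\\
\psi=0,\quad |\nabla\psi|^2+2gY&=Q &&\text{on }S,\\
\psi&=-m &&\text{on }Y=0,
\end{aligned}
\end{equation}
describes two-dimensional gravity waves in a frame that moves with them. The fluid domain $\Omega$ lies between the bed $Y=0$ and the free surface $S$, the velocity is $(\psi_Y,-\psi_X)$, and the vorticity function $\gamma$ is prescribed. The surface cannot rise above $Y=Q/2g$, and a wave that attains this height is called \emph{highest} or \emph{extreme}.

Two questions go back to Stokes: whether the waves of a given family approach a highest one, and what its crest looks like. For $\gamma=0$ a highest wave exists \cite{Toland78}, and its crest is a corner of $120^\circ$ \cite{AFT,Plotnikov}. The same programme has been carried out for nonlocal model equations of Whitham type. Their highest waves were constructed in \cite{EW,EJC}, and Ehrnstr\"om, M\ae hlen and Varholm \cite{EMV} found the exact leading-order behaviour at the crest; see also \cite{Lien}. The result of \cite{EMV} is not tied to a particular kernel or nonlinearity, but holds for monotone solutions of whole classes of equations. It is natural to ask for a statement of this generality for \eqref{eq:euler} itself, with $\gamma$ as the free datum.

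Here both questions have been answered only in part. Constantin and Strauss \cite{CS} constructed continua of unidirectional waves along which the horizontal velocity approaches zero somewhere in the fluid. Highest waves have been obtained within the unidirectional class, under sign conditions on $\gamma$ \cite{Varvaruca} or with a variable period \cite{KL}. As for the crest, V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11,VW12} showed, under certain hypotheses, that the surface has a Stokes corner, a cusp or a horizontal tangent at a stagnation point. They excluded the horizontal tangent under a sign condition on the vorticity.

One cannot expect a family of rotational waves to stay unidirectional, or its profiles to stay graphs. Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV16} constructed global curves for constant vorticity that permit critical layers and overhang, and conjectured that these end either in a corner or in a surface that touches itself. They proved a priori bounds for downstream waves in \cite{CSV21}, and amplitude bounds for weak adverse vorticity are found in \cite{HS}. Touching waves do exist \cite{HW}, and a computer-assisted proof shows that one of the curves reaches such a wave \cite{CH}. For general $\gamma$, global bifurcation with critical layers is due to Varholm \cite{Varholm} and, with overhang, to Wahl\'en and Weber \cite{WW}. The theorem in \cite{WW} ends in a list of alternatives. Besides surface stagnation and self-intersection, it includes unbounded parameters or norms, a degenerating conformal map, contact with the bed, and return to a laminar flow. The nodal analysis there requires a spectral assumption on $\gamma$.

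We show that, for every bounded vorticity function, there is a continuum for which only two endings are possible. Either the surface touches itself, or the waves converge to a highest wave whose profile $Y=h(X)$ near the crest satisfies
\begin{equation}\label{eq:corner}
\lim_{X\to0}\frac{h(0)-h(X)}{|X|}=\frac1{\sqrt3}\qquad\text{and}\qquad \lim_{X\to\pm0}h'(X)=\mp\frac1{\sqrt3}.
\end{equation}
The proof cannot use the holomorphic structure that is available for constant vorticity, nor a maximum principle for the semilinear equation. It rests on estimates in which $\gamma$ enters only through $\sup|\gamma|$. We outline these in Section~\ref{sec:overview}, before stating the results in Section~\ref{sec:setup}.

\section{Background and overview}\label{sec:overview}
Let $g=1$. Following \cite{CV}, we view $\Omega$ as the image of a strip under a conformal map $Z$, and write $\Psi=\psi\circ Z$. On the surface, let $q$ be the speed of the fluid, $\theta$ the downward inclination of the tangent, and $p$ the normal derivative of $\Psi$. Then
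\begin{equation}\label{eq:nekrasov}
\log|Z'|=\log p-\log q,\qquad (q^3)'=3p\sin\theta,
\end{equation}
and $-\theta$ is conjugate to $\log|Z'|$. For irrotational flow $p$ is constant, and \eqref{eq:nekrasov} is Nekrasov's equation. On the lower half-plane, with $p=\Lambda$, it has Stokes' explicit solution
\begin{equation}\label{eq:stokes}
Z=-iK(i\zeta)^{2/3},\qquad \tfrac23K^{3/2}=\Lambda,
\end{equation}
for which $\theta=\pi/6$ to the right of the crest. Vorticity enters \eqref{eq:nekrasov} only through $p$. Most of our work therefore goes into trapping $p$ between two positive constants.

\subsection*{The upper bound}
The contribution of the vorticity to $p$ is controlled by a quadratic expression in the height of the surface. This can be absorbed on intervals where the height oscillates little. The danger is that a large body of fluid is joined to the rest by a thin neck, and is thus crowded into a tiny conformal interval. Gravity prevents this, because the neck has to carry the weight above it.

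\subsection*{The lower bound}
Away from stagnation, a zero of $p$ would force $Z'$ to vanish faster than univalence allows. At a stagnant crest, it would force the surface to be flat and the velocity to be small. The flat case is the one for which \cite{VW12} needs a sign condition. We exclude it using that the vertical velocity has one sign between crest and trough. This gives an inequality in the spirit of Sternberg and Zumbrun \cite{SZ}, in which $\gamma$ does not appear at all. Once $p(0)>0$ is known, the Weiss-type monotonicity formula of \cite{VW11,VW12} identifies the crest with \eqref{eq:stokes}.

\subsection*{Continuation}
As in \cite{WW}, we write the problem as a compact perturbation of the identity, although our formulation is based on \eqref{eq:nekrasov}. A single continuum may well connect two laminar flows. We therefore apply the counting argument of Rabinowitz \cite{Rabinowitz} to all bifurcation points of monotone waves at once. Their total index is nonzero, and this replaces spectral and transversality hypotheses.

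\section{Setup}\label{sec:setup}
After rescaling length and time, we may take $g=1$ and the period to be $2\pi$. We fix the conformal depth $d>0$, and let
\[
\Sigma=\{\zeta=x+iy:-d<y<0\},\qquad \Sigma^+=\Sigma\cap\{0<x<\pi\}.
\]
The line $y=0$ is called the \emph{top}, and the other three sides of $\Sigma^+$ its \emph{walls}. The mean of a periodic function $u$ of $x$ is denoted by $[u]$.

\begin{assumption}\label{ass:gamma}
The vorticity function $\gamma\in C^2(\R)$ satisfies $|\gamma|\le G$ for some $G<\infty$.
\end{assumption}

We put $\Gamma(s)=\int_0^s\gamma$. A \emph{solution} consists of constants $Q,m$ and functions $Z=U+iV$ and $\Psi$ in $C^3(\ol\Sigma)$ with the following properties. The map $Z$ is holomorphic with $Z'\ne0$ on $\ol\Sigma$, both $Z-\zeta$ and $\Psi$ are $2\pi$-periodic, $U$ is odd and $V,\Psi$ are even in $x$, and
\begin{equation}\label{eq:problem}
\begin{aligned}
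\Delta\Psi&=\gamma(\Psi)|Z'|^2&&\text{in }\Sigma,\\
\Psi=0,\quad p&=q|Z'|&&\text{on }y=0,\\
V=0,\quad \Psi&=-m&&\text{on }y=-d,
\end{aligned}
\end{equation}
where
\[
v=V(\cdot,0),\qquad p=\Psi_y(\cdot,0),\qquad q=(Q-2v)^{1/2}>0.
\]
The sign of $p$ is a normalisation, as $(\Psi,\gamma(s))$ may be replaced by $(-\Psi,-\gamma(-s))$. A solution is \emph{laminar} if $Z=\zeta+id$ and $\Psi_x=0$. The function $\psi=\Psi\circ Z^{-1}$ is always defined locally, and
\[
W=\frac{\Psi_y+i\Psi_x}{Z'}=(\psi_Y+i\psi_X)\circ Z
\]
is the complex velocity.

\begin{assumption}\label{ass:monotone}
The solution satisfies $\im W>0$ in $\Sigma^+$, and $0<U(x,0)\le\pi$ for $0<x<\pi$.
\end{assumption}

Such a solution is called a \emph{monotone wave}. We will see that its surface descends from a crest at $x=0$ to a trough at $x=\pi$, and that it solves \eqref{eq:euler}. It may overhang and have interior stagnation points. It is \emph{touching} if $U(x,0)=\pi$ for some $x\in(0,\pi)$, in which case the surface meets itself above the trough.

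An \emph{extreme wave} is defined like a monotone wave, except that $q$ vanishes at the crests $2\pi\mathbb Z$. At these points we only require $Z$ to be continuous and $\Psi$ to be $C^1$. The wave has a \emph{Stokes corner} if, near the crest, its surface is a graph that satisfies \eqref{eq:corner}.

\begin{main-theorem}
Let $d>0$, and let $\gamma$ satisfy Assumption~\ref{ass:gamma}.
\begin{enumerate}
\item[(i)] There is a constant $C$, depending only on $d$ and $G$, such that every monotone wave satisfies
\[
Q+|m|+\|v\|_{C^{2/3}}+\|\Psi\|_{C^{1,1/3}(\ol\Sigma)}\le C,\qquad \min\{\min p,\ q(\pi),\ v(\pi)\}\ge 1/C.
\]
\item[(ii)] Every sequence of monotone waves has a subsequence that converges to a laminar flow, to a monotone wave, or to an extreme wave with a Stokes corner. The convergence is uniform, and in $C^3$ away from stagnant crests.
\item[(iii)] There is a set of laminar flows and non-touching monotone waves, connected in $C^3$, which contains a laminar flow and a sequence that converges either to a touching wave or to an extreme wave with a Stokes corner.
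\end{enumerate}
\end{main-theorem}

The upper bounds in (i) are Propositions~\ref{prop:global} and \ref{prop:holder}. The lower bounds and (ii) are contained in Propositions~\ref{prop:limit} and \ref{prop:corner}, and (iii) is Proposition~\ref{prop:continuum}. Parts (i) and (ii) concern all monotone waves, so they apply also to the curves for constant vorticity in \cite{CSV16}.

Since the bounds depend only on $G$, they reach discontinuous vorticity, such as layered currents. For $\gamma\in L^\infty(\R)$, a \emph{weak wave} is a pair with $Z\in C(\ol\Sigma)$ univalent in $\Sigma$ and $\Psi\in C^1(\ol\Sigma)$. It has the same symmetries and boundary conditions as a solution, where $Z$ is $C^1$ with $Z'\neq0$ except at stagnant crests, and it satisfies
\begin{equation}\label{eq:weak}
\Delta\Psi=f|Z'|^2,\qquad f\nabla\Psi=\nabla\Gamma(\Psi),\qquad f\in L^\infty(\Sigma).
\end{equation}
Thus $\Delta\psi=\gamma(\psi)$ almost everywhere on the set where the fluid moves, and the steady Euler equations hold.

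\begin{corollary}[Rough and weak vorticity]\label{cor:rough}
For every $d>0$ and $\gamma\in L^\infty(\R)$, there is a weak wave that is touching or has a stagnant crest with a Stokes corner. Moreover, there is an $\varepsilon(d)>0$ such that one with a Stokes corner exists whenever $\|\gamma\|_{L^\infty}\le\varepsilon(d)$.
\end{corollary}

By \cite{CH}, a bifurcation curve can indeed reach a touching wave. Except for weak vorticity, we do not decide which of the two endings occurs.

\subsection{Preliminaries}
For any solution, $Z'$ is real and nonzero on the bed and has mean one there, so it is positive on the bed. Hence $\log Z'=\tau-i\theta$ is periodic, $\theta=0$ on the walls, and $[v]=d$. The surface has unit tangent $\mathbf t=(\cos\theta,-\sin\theta)$, outward normal $\mathbf n=(\sin\theta,\cos\theta)$ and arc length $\dd s=|Z'|\dd x$. On it, $\nabla\psi=q\mathbf n$ and $W=qe^{i\theta}$. Differentiating along the surface gives
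\begin{equation}\label{eq:hessian}
\mathbf n\cdot D^2\psi\,\mathbf t=q_s=\frac{\sin\theta}{q},\qquad \mathbf t\cdot D^2\psi\,\mathbf t=q\theta_s.
\end{equation}
We write $v_c,q_c$ for the values of $v,q$ at $x=0$, and $v_t,q_t$ for those at $x=\pi$.

\begin{lemma}\label{lem:basic}
For any solution, $w=\im W$ satisfies
\begin{equation}\label{eq:linear}
\Delta w=\gamma'(\Psi)|Z'|^2w\ \text{ in }\Sigma^+,\qquad w=0\ \text{ on the walls},\qquad w_y=bw\ \text{ on the top},
\end{equation}
where $b=|Z'|(\gamma(0)/q+q^{-2}\cos\theta)-\theta_x$. It vanishes identically only for laminar flows.

For a monotone wave, $w(x,0)>0$ and $0<\theta(x,0)<\pi$ on $(0,\pi)$, and $0<v_t<d<v_c$. The map $Z$ is univalent in $\Sigma$, and sends $\Sigma^+$ onto
\[
\Omega^+=\{0<Y<v_c,\ 0<X<\xi(Y)\},
\]
where $\xi(v(x))=U(x,0)$, and $\xi=\pi$ below the trough. Finally,
\begin{equation}\label{eq:tauL2}
\|\tau(\cdot,0)\|_{L^2(0,\pi)}\le C(d).
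\end{equation}
\end{lemma}
\begin{proof}
The interior equation is the $X$-derivative of $\Delta\psi=\gamma(\psi)$. By \eqref{eq:hessian},
\[
\partial_{\mathbf n}\psi_X=\sin\theta\,(\gamma(0)-q\theta_s)+\cos\theta\,\frac{\sin\theta}{q},
\]
which is the condition on the top. If $w\equiv0$, then $\theta\equiv0$, so $Z'=1$ and $\Psi_x=0$.

For a monotone wave, a zero of $w(\cdot,0)=q\sin\theta$ in $(0,\pi)$ would contradict Hopf's lemma, since $w_y=bw$. Hence $0<\theta<\pi$ and $v'<0$ there. As $Z'>0$ on the walls, we have $v_t>0$, and $Z$ maps $\partial\Sigma^+$ bijectively onto the Jordan curve $\partial\Omega^+$. The argument principle and symmetry give the claims about $Z$.

Write $\log Z'=\sum_{k\ge0}a_k\cos k(\zeta+id)$. On the top, $\tau$ and $\theta$ have Fourier coefficients $a_k\cosh kd$ and $a_k\sinh kd$. Since $|\theta|\le\pi$, the function $\tau-a_0$ is bounded in $L^2$ on the top and uniformly on the bed. As $[e^\tau]=1$ on the bed, $a_0$ is bounded too.
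\end{proof}

The next lemma balances vorticity and vertical momentum in the part $\Omega^+(a)$ of $\Omega^+$ above the height $a$. We let $S^+(a)$ be the corresponding part of the surface, and introduce the pressure
\[
\Pi=\tfrac12(Q-|\nabla\psi|^2)-Y+\Gamma(\psi).
\]

\begin{lemma}\label{lem:balance}
For a monotone wave and $0\le a<v_c$,
\begin{align}
\int_{S^+(a)}q\dd s&=\int_{\Omega^+(a)}\gamma(\psi)+\int_0^{\xi(a)}\psi_Y(X,a)\dd X,\label{eq:flux}\\
|\Omega^+(a)|&=\int_0^{\xi(a)}(\Pi+\psi_X^2)(X,a)\dd X.\label{eq:weight}
\end{align}
\end{lemma}
\begin{proof}
Apply the divergence theorem to $\nabla\psi$ and to $(-\psi_X\psi_Y,\Pi+\psi_X^2)$. The second field has divergence $-1$, and is tangent to the surface and to the lines $X=0,\pi$.
\end{proof}

We will also use the field
\[
E=\psi_Y\nabla\psi_X-\psi_X\nabla\psi_Y,
\]
which equals $|W|^2\nabla\arg W$ where $W\ne0$. It is familiar from rigidity theorems for steady flows; see \cite{HN}. Both $\psi_X$ and $\psi_Y$ solve $\Delta u=\gamma'(\psi)u$, so \eqref{eq:hessian} yields
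\begin{equation}\label{eq:E}
\dv E=0\ \text{ in }\Omega^+,\qquad E\cdot\mathbf n=q\,\mathbf t\cdot D^2\psi\,\mathbf n=\sin\theta\ \text{ on the surface}.
\end{equation}

\begin{lemma}\label{lem:stability}
Let $\eta\in C^\infty(\ol{\Sigma^+})$ vanish near the walls, with $\eta_y=0$ on the top. Then every monotone wave satisfies
\begin{equation}\label{eq:stability}
-\int_{\Sigma^+}V\,\Delta(\eta^2)\le\int_{\Sigma^+}|W|^2|\nabla\eta|^2.
\end{equation}
\end{lemma}
\begin{proof}
Regard $\eta$ as a function on $\Omega^+$. On its support, $\varrho=\psi_Y/\psi_X$ is $C^2$ with $\nabla\varrho=-E/\psi_X^2$. Thus
\[
\dv(\eta^2\varrho E)=2\eta\varrho\,\nabla\eta\cdot E-\eta^2\frac{|E|^2}{\psi_X^2}\le\psi_Y^2|\nabla\eta|^2.
\]
On the surface $\varrho E\cdot\mathbf n=\cos\theta$, and $\cos\theta\dd s=V_y\dd x$. Integration and conformal invariance give $\int_0^\pi\eta^2V_y\dd x\le\int_{\Sigma^+}|W|^2|\nabla\eta|^2$, and Green's identity turns this into \eqref{eq:stability}.
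\end{proof}

We end with three standard local estimates, in the form that we need.

\begin{lemma}\label{lem:local}
Let $u$ be bounded in a disc centred at $\zeta_0$.
\begin{enumerate}
\item[(a)] If $|\Delta u|\lesssim|\zeta-\zeta_0|^\kappa|y|^{-2/3}$ with $0\le\kappa<2/3$, then $|\nabla u(\zeta)-\nabla u(\zeta_0)|\lesssim|\zeta-\zeta_0|^{\kappa+1/3}$ in a smaller disc.
\item[(b)] If $|\Delta u|\lesssim|\zeta-\zeta_0|^{2/3}$, then $\nabla u$ differs from an affine map by $O(|\zeta-\zeta_0|^{5/3})$.
\item[(c)] Let $L$ be holomorphic in a half-disc and continuous up to its diameter, with $|\im L|\le\pi$. A $C^{j,1/3}$ bound for $\re L$ on the diameter implies a $C^{j,1/3}$ bound for $L$ on smaller concentric closed half-discs.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to a harmonic term, $\nabla u$ is the Cauchy transform of $\Delta u$. Let $r=|\zeta-\zeta_0|$, and split the integral at $|\zeta'-\zeta_0|=2r$. In (a), the function $|y|^{-2/3}$ has mass $O(\rho^{4/3})$ on every disc of radius $\rho$. The inner part therefore contributes $O(r^{\kappa+1/3})$. So does the outer part, where the difference of the kernels is $O(r|\zeta'-\zeta_0|^{-2})$. For (b), subtract also the linear Taylor term of the kernel, which leaves $O(r^2|\zeta'-\zeta_0|^{-3})$ in the outer part. For (c), subtract the Schwarz integral of a cut-off of $\re L$, which is controlled by Privalov's theorem. The remainder has bounded imaginary part and extends by reflection.
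\end{proof}

\section{Uniform bounds}\label{sec:bounds}
In this section we adopt Assumptions~\ref{ass:gamma} and \ref{ass:monotone}. All constants depend only on $d$ and $G$. The amplitude is $A=v_c-v_t=(q_t^2-q_c^2)/2$.

\begin{lemma}\label{lem:amplitude}
We have $A\le C$ and $|m|\le C(1+q_t)$.
\end{lemma}
\begin{proof}
Let $B=\int_0^\pi\psi_Y(X,0)\dd X=\int_0^\pi\Psi_y(x,-d)\dd x$. The derivative of $y\mapsto\int_0^\pi\Psi\dd x$ differs from $B$ by at most $G|\Omega^+|$. Hence
\begin{equation}\label{eq:mB}
|\pi m/d-B|\le G|\Omega^+|\le G\pi(d+A).
\end{equation}
By \eqref{eq:weight} with $a=0$, the pressure has positive mean on the bed, so $B^2\le\pi^2(Q+2G|m|)$. Since $Q\le q_t^2+2d$ and $A\le q_t^2/2$, we obtain $B^2\le C(1+q_t^2+|B|)$, and thus $|B|\le C(1+q_t)$. Now \eqref{eq:flux} with $a=0$ gives
\[
\tfrac23Aq_t\le\tfrac13(q_t^3-q_c^3)=\int_0^\pi q|v'|\dd x\le\int_{S^+(0)}q\dd s\le C(1+A+q_t).
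\]
As $q_t\ge\sqrt{2A}$, this bounds $A$. The bound for $m$ follows from \eqref{eq:mB}.
\end{proof}

Next, we remove the vorticity from the velocity. Reflect $Z$ and $W$ across the bed, so that they are defined for $-2d\le y\le0$. In the physical plane, $\partial_{\ol Z}W=i\tilde f/2$, where $\tilde f$ is the odd extension of $\gamma(\psi)$. Let
\[
T(z)=\frac{i}{4\pi}\int\cot\Big(\frac{z-z'}2\Big)\tilde f(z')\dd X'\dd Y',
\]
with the integral taken over one period of the doubled fluid domain. This domain has bounded height by Lemma~\ref{lem:amplitude}, so $\|T\|_{C^{3/4}(\mathbb C)}\le C$. The function
\[
H=W-T\circ Z
\]
is periodic and holomorphic in the doubled strip.

\begin{proposition}\label{prop:global}
We have $Q+|m|+\sup|W|+\sup|\Psi|\le C$.
\end{proposition}
\begin{proof}
On both boundary lines of the doubled strip, $|H|=q+O(1)=q_t+O(1)$. Hence $|W|\le q_t+C$. In view of Lemma~\ref{lem:amplitude}, it suffices to bound $q_t$.

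Suppose that $q_t$ is large. Along each boundary line, $H$ then has the same winding number as $W=qe^{\pm i\theta}$, which is zero. So $H$ has no zeros, and the minimum principle shows that $q_t/2\le|W|\le2q_t$ everywhere. Being real on the walls and positive at the crest, $W$ is positive on the walls. Thus $\Theta=\arg W$ vanishes on the walls and equals $\theta$ on the top. Testing \eqref{eq:E} with $\Theta$, we find
\[
\frac{q_t^2}4\int_{\Omega^+}|\nabla\Theta|^2\le\int_{S^+(0)}\theta\sin\theta\dd s\le\int_{S^+(0)}\theta^2\dd s.
\]
On the other hand,
\[
\frac{q_t}2\int_{S^+(0)}\theta^2\dd s\le\int_{\Omega^+}\dv(\Theta^2\nabla\psi)\le\int_{\Omega^+}\big(4q_t|\Theta||\nabla\Theta|+G\Theta^2\big)\le Cq_t\int_{\Omega^+}|\nabla\Theta|^2.
\]
The last step is Poincar\'e's inequality on the horizontal sections $(0,\xi(Y))$, at whose left endpoints $\Theta=0$. Since $\Theta$ is not constant, $q_t\le C$.
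\end{proof}

The same decomposition gives a sharper bound near the crest. Let $\mc P[u]$ be the bounded harmonic function in $\Sigma$ that equals $u$ on the top and vanishes on the bed, and put $e=\min\{1,|Z-Z(0)|^{3/4}\}$. The holomorphic function $H+T(Z(0))$ is bounded, differs from $W$ by at most $Ce$, and has modulus at most $q+Ce$ on the top. Therefore
\begin{equation}\label{eq:Wcrest}
|W|\le C\big(\mc P[q+e]+e+|y|\big)\qquad\text{in }\Sigma.
\end{equation}

We now rule out thin necks.

\begin{lemma}\label{lem:neck}
For $0\le x\le\pi$,
\begin{equation}\label{eq:neck}
(v_c-v(x))^{3/2}\le CU(x,0).
\end{equation}
Moreover, $v$ has a modulus of continuity $\omega$ that depends only on $d$ and $G$.
\end{lemma}
\begin{proof}
Let $a=v(x)$. By Proposition~\ref{prop:global} and \eqref{eq:weight}, we have $|\Omega^+(a)|\le C\xi(a)$. Then \eqref{eq:flux} gives
\[
(2(v_c-a))^{3/2}\le q(x)^3-q_c^3\le3\int_{S^+(a)}q\dd s\le C\xi(a),
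\]
which is \eqref{eq:neck}.

The Dirichlet integral of $Z$ over a period is $2|\Omega^+|\le C$. Let $x_0\in\R$, and let $\delta>0$ be small. By the length--area inequality \cite[Chapter 2]{Pommerenke}, there is a $\rho\in(\delta,\sqrt\delta)$ such that the image of the half-circle $|\zeta-x_0|=\rho$ has length at most $\ell=C(\log(1/\delta))^{-1/2}$. We use this in three ways.

If $x_0=0$, the image meets $X=0$. Hence $U(\rho,0)\le\ell$, and $v_c-v(\delta)\le C\ell^{2/3}$ by \eqref{eq:neck}. If $x_0=\pi$, the image contains the point $Z(\pi-i\rho)$ below the trough, so $v(\pi-\delta)-v_t\le\ell$. If $x_0$ is at least $\sqrt\delta$ away from $\pi\mathbb Z$, then $v$ is monotone on $(x_0-\rho,x_0+\rho)$, and oscillates by at most $\ell$ there. The remaining points $x_0$ are covered by the first two cases, with $2\sqrt\delta$ in place of $\delta$.
\end{proof}

\begin{proposition}\label{prop:holder}
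We have $\|Z-\zeta\|_{C^{2/3}(\ol\Sigma)}+\|\Psi\|_{C^{1,1/3}(\ol\Sigma)}\le C$.
\end{proposition}
\begin{proof}
Let $\Phi\le0$ be the periodic solution of $\Delta\Phi=|Z'|^2$ that vanishes on $\partial\Sigma$. By comparison, $|\Psi-my/d|\le G|\Phi|$, so $|p-m/d|\le G\Phi_y$ on the top. For fixed $x$, the function $\Phi-(V-v(x))^2/2$ is harmonic, and Poisson's formula gives
\[
\Phi_y(x,0)=\frac{v(x)^2}{2d}+\frac{\pi}{8d^2}\int_\R\frac{(v(x+t)-v(x))^2}{\sinh^2(\pi t/2d)}\dd t.
\]
This is a version of a well-known commutator identity; compare \cite{Toland00,CSV21}. Consequently,
\begin{equation}\label{eq:pJ}
p(x)\le C+C\int_\R\frac{(v(x+t)-v(x))^2}{t^2}\dd t.
\end{equation}
Let $\ol p=\max p$. Since $|(q^3)'|\le3p$ by \eqref{eq:nekrasov},
\begin{equation}\label{eq:vq}
2|v(x+t)-v(x)|\le|q(x+t)^3-q(x)^3|^{2/3}\le(3\ol p|t|)^{2/3}.
\end{equation}
Inserting this and Lemma~\ref{lem:neck} in \eqref{eq:pJ}, we obtain for $0<\delta<1$ that
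\[
\ol p\le\frac C\delta+C\int_0^\infty\min\{\omega(\delta)^2,(\ol pt)^{4/3}\}\frac{\dd t}{t^2}\le\frac C\delta+C\omega(\delta)^{1/2}\,\ol p.
\]
A fixed small $\delta$ gives $\ol p\le C$. By \eqref{eq:vq}, $v$ is then bounded in $C^{2/3}$. Hence $|Z'|\le C|y|^{-1/3}$, and $Z-\zeta$ is bounded in $C^{2/3}(\ol\Sigma)$. Finally, $|\Delta\Psi|\le C|y|^{-2/3}$. After odd reflection across the top and the bed, Lemma~\ref{lem:local}(a) with $\kappa=0$ gives the bound for $\Psi$.
\end{proof}

\section{Limiting waves}\label{sec:limits}
Let $(Z_n,\Psi_n)$ be monotone waves. We allow them to have different vorticity functions $\gamma_n$, which satisfy Assumption~\ref{ass:gamma} with the same $G$. By Section~\ref{sec:bounds}, we may pass to a subsequence along which $Q_n$ and $m_n$ converge,
\[
Z_n\to Z\ \text{ uniformly},\qquad\Psi_n\to\Psi\ \text{ in }C^1(\ol\Sigma),\qquad\gamma_n(\Psi_n)\overset{*}{\rightharpoonup}f\ \text{ in }L^\infty,
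\]
and $\Gamma_n\to\Gamma$ locally uniformly. Throughout this section, symbols without an index refer to the limit, and implicit constants may depend on it.

The limit satisfies \eqref{eq:weak} with $|f|\le G$, and $Z$ is univalent in $\Sigma$ by Hurwitz's theorem. The function $p\ge0$ is in $C^{1/3}$, while $q\ge0$ is nondecreasing on $[0,\pi]$ with $|(q^3)'|\le3p$. The inequalities \eqref{eq:stability}, \eqref{eq:Wcrest} and \eqref{eq:neck} persist, since $W_n\to W$ boundedly and locally uniformly in $\Sigma$. It remains to see that $p$ has no zeros.

\begin{lemma}\label{lem:regularpoint}
If $q(x_0)>0$, then $p(x_0)>0$.
\end{lemma}
\begin{proof}
We first claim that a bound $p\lesssim|x-x_0|^\sigma$ with $\sigma>0$ implies $|Z'|\lesssim|\zeta-x_0|^\sigma$ near $x_0$. Given $\varepsilon\in(0,1)$, we have $|Z_n'|=p_n/q_n\le C|x-x_0-i\varepsilon|^\sigma$ on a fixed interval around $x_0$, for all large $n$. The function
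\[
\tau_n-\sigma\log|\zeta-x_0-i\varepsilon|
\]
is harmonic in the doubled strip, and is bounded above on that interval. Its other boundary values are controlled by \eqref{eq:tauL2}, up to a logarithmic term. Poisson's formula therefore bounds it above near $x_0$, uniformly in $n$ and $\varepsilon$. The claim follows.

Suppose that $p(x_0)=0$. The claim with $\sigma=1/3$ gives $|\Delta\Psi|\lesssim|\zeta-x_0|^{2/3}$. By Lemma~\ref{lem:local}(b), applied to the odd reflection of $\Psi$,
\[
p(x)=c_1(x-x_0)+O(|x-x_0|^{5/3}),
\]
and $c_1=0$ because $p\ge0$. The claim now gives $|Z'(x_0-is)|\lesssim s^{5/3}$. But $Z$ is univalent in the disc of radius $d/2$ that is tangent to the top at $x_0$, so $|Z'(x_0-is)|\gtrsim s$ by Koebe's distortion theorem. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:crestpoint}
If $q(0)=0$, then $p(0)>0$.
\end{lemma}
\begin{proof}
Suppose that $p(0)=0$, so that $p\lesssim|x|^{1/3}$. As in \eqref{eq:vq},
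\[
|v(x+t)-v(x)|\lesssim|t|^{2/3}(|x|+|t|)^{2/9}.
\]
Poisson's formula gives, for $\zeta$ near $0$,
\[
|Z'(\zeta)|\lesssim1+\int_\R\frac{|v(x+t)-v(x)|}{t^2+y^2}\dd t\lesssim|\zeta|^{2/9}|y|^{-1/3}.
\]
In particular, $|Z-Z(0)|\lesssim|\zeta|^{8/9}$ and $e\lesssim|\zeta|^{2/3}$. Lemma~\ref{lem:local}(a) with $\kappa=4/9$ improves the bound on $p$ to $p\lesssim|x|^{7/9}$. Hence
\[
q\lesssim|x|^{16/27},\qquad v_c-v=q^2/2\lesssim|x|^{32/27}.
\]
We insert the first of these bounds in \eqref{eq:Wcrest}, and the second in Poisson's formula for $V$. This yields
\begin{equation}\label{eq:flat}
|W|\lesssim|\zeta|^{16/27},\qquad V=v_c+c_0y+O(|\zeta|^{32/27})
\end{equation}
for some constant $c_0$. The maximum principle gives $V\le v_c(1+y/d)$, so $c_0\ge v_c/d\ge1$.

Fix a smooth $\eta$ with compact support in $\{x>0,\ y\le0\}$, such that $\eta_y(\cdot,0)=0$ and $\eta(\cdot,0)\not\equiv0$. We use $\eta(\zeta/\rho)$ in \eqref{eq:stability}. By \eqref{eq:flat}, the left-hand side equals
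\[
c_0\rho\int_0^\infty\eta(x,0)^2\dd x+O(\rho^{32/27}),
\]
while the right-hand side is $O(\rho^{32/27})$. This is impossible for small $\rho$.
\end{proof}

\begin{proposition}\label{prop:limit}
The limit is a weak wave with $p>0$ on $\R$, $q>0$ on $(0,\pi]$, and $v_t>0$. Away from stagnant crests, $\log Z_n'\to\log Z'$ uniformly on $\ol\Sigma$. If $\gamma_n=\gamma$ for all $n$, the convergence is in $C^3$ away from stagnant crests, and the limit is a laminar flow, a monotone wave or an extreme wave.
\end{proposition}
\begin{proof}
Suppose that $q(x_1)=0$ for some $x_1\in(0,\pi]$. Then $q=0$ on $[0,x_1]$, and $p(0)>0$ by Lemma~\ref{lem:crestpoint}. So $\tau_n=\log(p_n/q_n)\to\infty$ uniformly on an interval, contrary to \eqref{eq:tauL2}. Thus $q>0$ on $(0,\pi]$, and $p>0$ everywhere by the two lemmas.

Near a point of the top where $q>0$, the functions $\log p_n-\log q_n$ are bounded in $C^{1/3}$. By Lemma~\ref{lem:local}(c), so is $\log Z_n'$. Away from the top, $\log Z_n'$ is controlled by \eqref{eq:tauL2}. This proves the convergence and the boundary condition $p=q|Z'|$. Also, $v_t>0$ because $V_y=Z'>0$ on $x=\pi$.

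Now let $\gamma_n=\gamma$. If $\log Z_n'$ is locally bounded in $C^{j,1/3}$, with $j=0$ or $1$, then Schauder estimates bound $\Psi_n$ in $C^{j+2,1/3}$. Hence $p_n$ and $q_n$, and by Lemma~\ref{lem:local}(c) also $\log Z_n'$, are locally bounded in $C^{j+1,1/3}$. Two such steps give the convergence in $C^3$.

The limit $w=\im W\ge0$ solves \eqref{eq:linear}. If $w\equiv0$, then $v$ is constant and the limit is laminar. Otherwise $w>0$ in $\Sigma^+$, and $v'<0$ on $(0,\pi)$ as in Lemma~\ref{lem:basic}. Then $0<U(x,0)\le\pi$ on $(0,\pi)$ by \eqref{eq:neck}.
\end{proof}

As the $\gamma_n$ were allowed to vary, the lower bounds in part (i) of the Main Theorem follow by contradiction.

\subsection{The limit for the slope}
We can now identify the crest. The monotonicity formula below is that of V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11,VW12}. We include its derivation, since $\psi$ here is only a weak solution.

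\begin{proposition}\label{prop:corner}
If $q(0)=0$, then the limit has a Stokes corner. More precisely, with $K=(3p(0)/2)^{2/3}$,
\[
\lim_{x\searrow0}\frac{Z(x)-Z(0)}{x^{2/3}}=Ke^{-i\pi/6}\qquad\text{and}\qquad\lim_{x\searrow0}x^{1/3}Z'(x)=\tfrac23Ke^{-i\pi/6}.
\]
\end{proposition}
\begin{proof}
Move the crest to the origin of the physical plane, so that $\Omega\subset\{Y<0\}$ and $q^2=-2Y$ on the surface. The positive harmonic function $\re(iZ)^{1/2}$ is comparable to $|Z|^{1/2}$, and so dominates a multiple of $q+e$ on the top. Moreover, $|y|\lesssim|V|$. Hence \eqref{eq:Wcrest} gives the first of the bounds
\begin{equation}\label{eq:growth}
|\nabla\psi|\lesssim|Z|^{1/2},\qquad|\psi|\lesssim|Z|^{3/2}
\end{equation}
near the crest. The second follows by integrating vertically up to the surface.

Write $\mathbf x=(X,Y)$, and for small $r$ let $D_r=\Omega\cap\{|\mathbf x|<r\}$ and $C_r=\Omega\cap\{|\mathbf x|=r\}$. By \eqref{eq:weak}, the field
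\[
\big(|\nabla\psi|^2+2\Gamma(\psi)-2Y\big)\mathbf x-2(\mathbf x\cdot\nabla\psi)\nabla\psi
\]
has divergence $4\Gamma(\psi)-6Y$. It is continuous up to the surface and tangent to it. We integrate this divergence and that of $\psi\nabla\psi$ over $D_r$, where the crest does not contribute because of \eqref{eq:growth}. For almost every $r$,
\begin{align*}
r\int_{C_r}\big(|\nabla\psi|^2-2Y-2\psi_r^2\big)&=-6\int_{D_r}Y+O(r^{7/2}),\\
\int_{D_r}|\nabla\psi|^2&=\int_{C_r}\psi\psi_r+O(r^{7/2}).
\end{align*}
It follows that the locally absolutely continuous function
\[
M(r)=\frac1{r^3}\int_{D_r}\big(|\nabla\psi|^2-2Y\big)-\frac3{2r^4}\int_{C_r}\psi^2
\]
satisfies
\[
M'(r)=\frac2{r^3}\int_{C_r}\Big(\psi_r-\frac{3\psi}{2r}\Big)^2+O(r^{-1/2}).
\]
Since $M$ is bounded by \eqref{eq:growth}, we conclude that
\begin{equation}\label{eq:weiss}
\int_{D_r}|\mathbf x|^{-5}\big(\mathbf x\cdot\nabla\psi-\tfrac32\psi\big)^2\to0\qquad\text{as }r\to0.
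\end{equation}

Let $\Lambda=p(0)>0$, and rescale by setting
\[
Z_\rho(\zeta)=\rho^{-2/3}Z(\rho\zeta),\qquad W_\rho(\zeta)=\rho^{-1/3}W(\rho\zeta).
\]
By Proposition~\ref{prop:holder}, any sequence $\rho\to0$ has a subsequence along which $Z_\rho\to Z_0$ locally uniformly in the closed lower half-plane. Because $\Psi\in C^1(\ol\Sigma)$, we have $W_\rho Z_\rho'\to\Lambda$ and $\Psi(\rho\zeta)/\rho\to\Lambda y$. Also $|W_\rho|\lesssim|\zeta|^{1/3}$ by \eqref{eq:growth}, so $Z_0'$ has no zeros.

The integral in \eqref{eq:weiss} is invariant under this scaling, and $\mathbf x\cdot\nabla\psi=\im(ZW)$. In the limit we therefore get
\[
\im(Z_0/Z_0')=\tfrac32y.
\]
By symmetry, $Z_0/Z_0'$ is imaginary on the imaginary axis, so $Z_0/Z_0'=3\zeta/2$. Hence $Z_0=-iK(i\zeta)^{2/3}$ for some $K>0$.

In particular, $q_\rho^2=-2\im Z_\rho(\cdot,0)\to Kx^{2/3}$ for $x>0$. Near $x=1$, the functions $\log|Z_\rho'|=\log p(\rho\,\cdot)-\log q_\rho$ are then bounded in $C^{1/3}$ on the top. Lemma~\ref{lem:local}(c) shows that $Z_\rho'(1)\to Z_0'(1)=\frac23Ke^{-i\pi/6}$. The boundary condition gives $\frac23K^{3/2}=\Lambda$, so $K$ does not depend on the subsequence. This proves both limits, and they imply \eqref{eq:corner}.
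\end{proof}

\section{Global continuation}\label{sec:continuation}
We return to a fixed $\gamma$ that satisfies Assumption~\ref{ass:gamma}, and write $Q=\lambda^2+2d$ with $\lambda>0$. Our unknowns are an even periodic function $\sigma\in C^{1/2}(\R)$ of mean zero, and a function $\Psi\in C(\ol\Sigma)$ that is even and periodic in $x$.

Let $L$ be the periodic holomorphic function in $\Sigma$ that is real on the bed and has real part $\sigma$ on the top. We define $Z$, and with it $v$ and $q$, by
\[
Z'=e^L/[e^{L(\cdot-id)}],\qquad Z(-id)=0.
\]
Let $\tilde\Psi$ be the periodic solution of $\Delta\tilde\Psi=\gamma(\Psi)|Z'|^2$ that vanishes on the top and is constant on the bed. We choose this constant so that $\tilde p=\tilde\Psi_y(\cdot,0)$ has the same mean as $q|Z'|$. On the open set where $Q>2\max v$ and $\tilde p>0$, we put
\[
\mc F(\lambda,\sigma,\Psi)=\big(\log(\tilde p/q)-[\log(\tilde p/q)],\ \tilde\Psi\big).
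\]
This map is $C^1$. By $W^{2,8}$ estimates it takes values in $C^{3/4}\times C^1$, and it is compact on small neighbourhoods of compact sets.

At a fixed point of $\mc F(\lambda,\cdot)$, the function $p$ is a constant multiple of $q|Z'|$, and the constant is one by the choice of mean. The bootstrap in the proof of Proposition~\ref{prop:limit} shows that the fixed points are exactly the solutions of \eqref{eq:problem}, and that convergence of fixed points implies convergence in $C^3$. The laminar flows are $(\lambda,0,\Psi^\lambda)$, where $\Psi^\lambda(y)$ solves $\Psi''=\gamma(\Psi)$ with $\Psi(0)=0$ and $\Psi'(0)=\lambda$.

For any solution, let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of the quadratic form
\[
\int_{\Sigma^+}\big(|\nabla u|^2+\gamma'(\Psi)|Z'|^2u^2\big)-\int_0^\pi bu(x,0)^2\dd x
\]
relative to $L^2(\Sigma^+)$, on the functions in $H^1(\Sigma^+)$ that vanish on the walls. They depend continuously on the solution. The first is simple, and has a positive eigenfunction. We write $\mu(\lambda)$ for the value of $\mu_1$ at a laminar flow, and let $\mc L=\{\lambda:\mu(\lambda)=0\}$.

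\begin{lemma}\label{lem:index}
We have $\mu(\lambda)<0$ for small $\lambda$, and $\mu(\lambda)>0$ for large $\lambda$. If $\lambda\notin\mc L$ is sufficiently close to the compact set $\mc L$, then the laminar flow is a nondegenerate fixed point with Leray--Schauder index $\sgn\mu(\lambda)$.
\end{lemma}
\begin{proof}
At a laminar flow $b=\gamma(0)/\lambda+\lambda^{-2}$. On functions $\phi(y)\sin kx$, the form reduces to a multiple of
\[
\mc Q_k(\phi)=\int_{-d}^0\big(\phi'^2+(k^2+\gamma'(\Psi^\lambda))\phi^2\big)\dd y-b\phi(0)^2,\qquad\phi(-d)=0,
\]
whose lowest eigenvalue is $\mu(\lambda)+k^2-1$. As $\lambda\to0$ we have $b\to\infty$, so $\mu(\lambda)<0$. For large $\lambda$ we have $\Psi^\lambda_y\ge\lambda/2$, and the substitution $\phi=\Psi_y^\lambda\chi$ gives
\[
\mc Q_1(\phi)=\int_{-d}^0(\Psi_y^\lambda)^2(\chi'^2+\chi^2)\dd y-\chi(0)^2,
\]
which is positive definite.

The derivative of $\mc F(\lambda,\cdot)$ at the laminar flow preserves each Fourier mode $\cos kx$, and the index is the product of the indices of the modes. For $k=0$, the derivative is $\phi\mapsto\tilde\phi$, where $\tilde\phi''=\gamma'(\Psi^\lambda)\phi$ and $\tilde\phi(0)=\tilde\phi'(0)=0$. This is a Volterra operator, and has index one.

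For $k\ge1$, put $s_k(y)=\sinh(k(y+d))/(k\cosh kd)$. The derivative sends $(\alpha,\phi(y))\cos kx$ to $(\tilde\alpha,\tilde\phi(y))\cos kx$, where $\tilde\phi(0)=\tilde\phi(-d)=0$ and
\[
\tilde\phi''-k^2\tilde\phi=\gamma'(\Psi^\lambda)\phi+2\alpha\gamma(\Psi^\lambda)s_k',\qquad\tilde\alpha=\frac{\tilde\phi'(0)}\lambda+\frac{\alpha s_k(0)}{\lambda^2}.
\]
The Dirichlet eigenvalues of $-\partial_y^2+1+\gamma'(\Psi^\lambda)$ lie strictly above $\mu(\lambda)$. For $\lambda$ near $\mc L$, the Dirichlet operator $-\partial_y^2+k^2+t\gamma'(\Psi^\lambda)$ is therefore positive for all $k\ge1$ and $t\in[0,1]$. So the $\phi$-block has index one, and the index of the mode is the sign of the Schur complement. This complement is $c_k=1-\tilde\alpha$, computed for $\alpha=1$ and $\tilde\phi=\phi$.

Let $\beta_k$ solve $\beta''=(k^2+\gamma'(\Psi^\lambda))\beta$ with $\beta(-d)=0$ and $\beta(0)=1$. One checks that the required function is $\phi=\Psi_y^\lambda s_k-\lambda s_k(0)\beta_k$. Since $s_k'(0)=1$, we get
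\[
c_k=s_k(0)\big(\beta_k'(0)-b\big)=s_k(0)\min_{\phi(0)=1}\mc Q_k(\phi).
\]
Thus $c_k$ has the sign of $\mu(\lambda)+k^2-1$, which is positive for $k\ge2$.
\end{proof}

Let $\mc S$ be the set of solutions with $\mu_1=0$. For a non-laminar solution, $w=\im W$ is an eigenfunction with eigenvalue zero, by Lemma~\ref{lem:basic}. This has two consequences. First, $w$ has one sign in $\Sigma^+$ for every non-laminar member of $\mc S$, and translation by half a period reverses the sign. Second, every non-laminar solution close to a member of $\mc S$ belongs to $\mc S$, because it has $\mu_2>0$.

Let $\mc S_0\subset\mc S$ consist of the solutions with $0<U(x,0)<\pi$ for $0<x<\pi$. This condition is invariant under the translation, and it is open because $U_x>0$ at $x=0$ and $x=\pi$. Hence $\mc S_0$ is locally compact. It consists of the laminar flows with $\lambda\in\mc L$, and of non-touching monotone waves and their translates.

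\begin{proposition}\label{prop:continuum}
Some component of $\mc S_0$ that contains a laminar flow is not compact. Consequently, part \textup{(iii)} of the Main Theorem holds.
\end{proposition}
\begin{proof}
Suppose that all these components are compact. In a locally compact Hausdorff space, a compact component has a compact open neighbourhood. Since $\mc L$ is compact, there is thus a compact and relatively open $\mc K\subset\mc S_0$ that contains all laminar flows with $\lambda\in\mc L$. By the remarks above, every non-laminar solution close to $\mc K$ belongs to $\mc K$.

Cover $\mc L$ by finitely many intervals $(a_j,b_j)$ with disjoint closures, chosen so close to $\mc L$ that Lemma~\ref{lem:index} applies on each $[a_j,b_j]\setminus\mc L$. Let $\mc O$ be the union of the $\varepsilon$-neighbourhood of $\mc K$ and the tubes
\[
\{a_j<\lambda<b_j,\ \|(\sigma,\Psi-\Psi^\lambda)\|<\varepsilon\}.
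\]
For small $\varepsilon$, the map $\mc F$ is defined and compact on $\ol{\mc O}$. Also, all non-laminar solutions in $\ol{\mc O}$ lie in $\mc K$, since the laminar flows in the closed tubes are nondegenerate unless $\lambda\in\mc L$. The only solutions on $\partial\mc O$ are therefore the laminar flows at the endpoints $a_j$ and $b_j$.

The degree of $I-\mc F(\lambda,\cdot)$ on the slice of $\mc O$ at $\lambda$ is then locally constant away from these endpoints. By excision and Lemma~\ref{lem:index}, it jumps by $\sgn\mu(a_j)$ at $a_j$, and by $-\sgn\mu(b_j)$ at $b_j$. It is zero for small and for large $\lambda$, so
\[
\sum_j\big(\sgn\mu(b_j)-\sgn\mu(a_j)\big)=0.
\]
But $\mu$ keeps its sign between consecutive intervals, is negative before the first, and is positive after the last. The sum therefore equals $2$, which is a contradiction.

Take a non-compact component, and translate each member with $w<0$ by half a period. This operation is continuous, since it fixes the laminar flows. The result is a connected set of laminar flows and non-touching monotone waves, and it contains a sequence with no subsequence that converges in $\mc S_0$. As $\mc L$ is compact, we may assume that the sequence consists of monotone waves. By Propositions~\ref{prop:limit} and \ref{prop:corner}, a subsequence converges to a touching wave or to an extreme wave with a Stokes corner.
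\end{proof}

\subsection{Rough and weak vorticity}
It remains to prove Corollary~\ref{cor:rough}. We first note that contact survives the limit in Section~\ref{sec:limits}. Indeed, suppose that $U_n(x_n,0)=\pi$ with $x_n\in(0,\pi)$ and $x_n\to x_*$. Then $U(x_*,0)=\pi$, so $x_*\ne0$. Also $x_*\ne\pi$, because Proposition~\ref{prop:limit} shows that $U_n(\cdot,0)$ is strictly increasing on a fixed neighbourhood of $\pi$ for large $n$.

\begin{proof}[Proof of Corollary~\ref{cor:rough}]
Let $\gamma_n$ be mollifications of $\gamma$, so that $|\gamma_n|\le\|\gamma\|_{L^\infty}$ and $\Gamma_n\to\Gamma$. By the Main Theorem, each $\gamma_n$ admits a monotone wave that is touching or has $q_c\le1/n$. A subsequence converges to a weak wave for $\gamma$. This wave is touching or has $q(0)=0$, and in the second case it has a Stokes corner by Proposition~\ref{prop:corner}.

For the last statement, it suffices to show that there are no touching monotone waves when $G$ is small. Otherwise we obtain a touching limit with $f=0$ and $\Gamma=0$. It is smooth away from stagnant crests, and we may argue as Spielvogel \cite{Spielvogel} did. The pressure $\Pi$ is continuous and superharmonic, vanishes on the surface, and has $\Pi_Y=-1$ on the bed. It is therefore positive in the fluid. Hopf's lemma and \eqref{eq:hessian} give
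\[
q^2\theta_s-\cos\theta=\partial_{\mathbf n}\Pi<0\qquad\text{for }0<x<\pi.
\]
Since $\theta$ tends to $0$ or $\pi/6$ as $x\searrow0$, it can never reach $\pi/2$. So $U(\cdot,0)$ is strictly increasing on $(0,\pi)$, and the limit is not touching after all.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} 148 (1982), 193--214.
\bibitem{CH} M. Cadiot and S. V. Haziot, Global bifurcation and the constructive existence of overhanging periodic steady water waves, arXiv:2607.13567 (2026).
\bibitem{CS} A. Constantin and W. Strauss, Exact steady periodic water waves with vorticity, \emph{Comm. Pure Appl. Math.} 57 (2004), 481--527.
\bibitem{CSV16} A. Constantin, W. Strauss and E. V\u{a}rv\u{a}ruc\u{a}, Global bifurcation of steady gravity water waves with critical layers, \emph{Acta Math.} 217 (2016), 195--262.
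\bibitem{CSV21} A. Constantin, W. Strauss and E. V\u{a}rv\u{a}ruc\u{a}, Large-amplitude steady downstream water waves, \emph{Comm. Math. Phys.} 387 (2021), 237--266.
\bibitem{CV} A. Constantin and E. V\u{a}rv\u{a}ruc\u{a}, Steady periodic water waves with constant vorticity: regularity and local bifurcation, \emph{Arch. Ration. Mech. Anal.} 199 (2011), 33--67.
\bibitem{EJC} M. Ehrnstr\"om, M. A. Johnson and K. M. Claassen, Existence of a highest wave in a fully dispersive two-way shallow water model, \emph{Arch. Ration. Mech. Anal.} 231 (2019), 1635--1673.
\bibitem{EMV} M. Ehrnstr\"om, O. I. H. M\ae hlen and K. Varholm, On the precise cusped behaviour of extreme solutions to Whitham-type equations, arXiv:2302.08856 (2023).
\bibitem{EW} M. Ehrnstr\"om and E. Wahl\'en, On Whitham's conjecture of a highest cusped wave for a nonlocal dispersive equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019), 1603--1637.
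\bibitem{HN} F. Hamel and N. Nadirashvili, Shear flows of an ideal fluid and elliptic equations in unbounded domains, \emph{Comm. Pure Appl. Math.} 70 (2017), 590--608.
\bibitem{HS} S. V. Haziot and W. A. Strauss, Amplitude bounds of steady rotational water waves, arXiv:2405.06529 (2024).
\bibitem{HW} V. M. Hur and M. H. Wheeler, Overhanging and touching waves in constant vorticity flows, \emph{J. Differential Equations} 338 (2022), 572--590.
\bibitem{KL} V. Kozlov and E. Lokharu, Global bifurcation and highest waves on water of finite depth, \emph{Arch. Ration. Mech. Anal.} 247 (2023), 98.
\bibitem{Lien} R. \O. Lien, Higher-order estimates of highest waves of the Whitham equation, arXiv:2609.24447 (2026).
\bibitem{Plotnikov} P. I. Plotnikov, A proof of the Stokes conjecture in the theory of surface waves, \emph{Stud. Appl. Math.} 108 (2002), 217--244; Russian original 1982.
\bibitem{Pommerenke} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, Berlin, 1992.
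\bibitem{Rabinowitz} P. H. Rabinowitz, Some global results for nonlinear eigenvalue problems, \emph{J. Funct. Anal.} 7 (1971), 487--513.
\bibitem{Spielvogel} E. R. Spielvogel, A variational principle for waves of infinite depth, \emph{Arch. Ration. Mech. Anal.} 39 (1970), 189--205.
\bibitem{SZ} P. Sternberg and K. Zumbrun, A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces, \emph{J. Reine Angew. Math.} 503 (1998), 63--85.
\bibitem{Toland78} J. F. Toland, On the existence of a wave of greatest height and Stokes's conjecture, \emph{Proc. Roy. Soc. London Ser. A} 363 (1978), 469--485.
\bibitem{Toland00} J. F. Toland, Stokes waves in Hardy spaces and as distributions, \emph{J. Math. Pures Appl.} 79 (2000), 901--917.
\bibitem{Varholm} K. Varholm, Global bifurcation of waves with multiple critical layers, \emph{SIAM J. Math. Anal.} 52 (2020), 5066--5089.
\bibitem{Varvaruca} E. V\u{a}rv\u{a}ruc\u{a}, On the existence of extreme waves and the Stokes conjecture with vorticity, \emph{J. Differential Equations} 246 (2009), 4043--4076.
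\bibitem{VW11} E. V\u{a}rv\u{a}ruc\u{a} and G. S. Weiss, A geometric approach to generalized Stokes conjectures, \emph{Acta Math.} 206 (2011), 363--403.
\bibitem{VW12} E. V\u{a}rv\u{a}ruc\u{a} and G. S. Weiss, The Stokes conjecture for waves with vorticity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012), 861--885.
\bibitem{WW} E. Wahl\'en and J. Weber, Large-amplitude steady gravity water waves with general vorticity and critical layers, \emph{Duke Math. J.} 173 (2024), 2197--2258.
\end{thebibliography}

\end{document}
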